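\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\ue}{\mathbf u}
\newcommand{\fe}{\mathbf f}
\newcommand{\ab}{\mathbf a}
\newcommand{\he}{\mathbf h}
\newcommand{\n}{\mathbf n}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title{Polynomial a priori bounds for the steady Navier--Stokes problem with inflow and outflow in plane and axially symmetric domains\footnote{{\it Mathematics Subject Classification}: 35Q30, 35B45, 76D03, 76D05. {\it Key words}: stationary Navier--Stokes equations, a priori estimate, Reynolds number, total head pressure.}}
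\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider steady viscous incompressible flows in a bounded domain, driven by a force and by boundary data with an arbitrary normal component. The classical a priori bound for such flows grows exponentially with the Reynolds number, and for large fluxes the known bound is not effective. We prove that in a plane domain every solution is bounded by a power of the Reynolds number, whatever the fluxes. The same holds for axially symmetric three-dimensional flows, up to a factor that depends only on the fluxes through the toroidal boundary components.
\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$, $n=2,3$, be a bounded domain with $C^\infty$ boundary. We are concerned with the size of the solutions of
\begin{equation}\label{NS}
\left\{\begin{array}{rcll}
-\nu\Delta\ue+(\ue\cdot\nabla)\ue+\nabla p&=&\fe&\text{in }\Omega,\\
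\dv\ue&=&0&\text{in }\Omega,\\
\ue&=&\ab&\text{on }\partial\Omega .
\end{array}\right.
\end{equation}
Denote by $\Gamma_j$ the connected components of $\partial\Omega$, by $\n$ the outward unit normal, and by
$$\F_j=\int_{\Gamma_j}\ab\cdot\n\,dS$$
the fluxes, whose sum must vanish. The data will be measured by the Reynolds number
\begin{equation}\label{Re}
R=2+\nu^{-1}\|\ab\|_{W^{3/2,2}(\partial\Omega)}+\nu^{-2}\|\fe\|_{L^2(\Omega)} .
\end{equation}

There are two classical ways to bound a solution of \eqref{NS}, and both go back to J.~Leray \cite{Leray}. The first one, in the form due to E.~Hopf \cite{Hopf}, uses a solenoidal extension of $\ab$ supported in an exponentially thin boundary strip. It applies when the $\F_j$ vanish or are small, and it gives
\begin{equation}\label{Hopf}
\|\ue\|_{W^{1,2}(\Omega)}\le C\nu\,e^{CR};
\end{equation}
see \cite[Chapter IX]{Galdi} for the construction and \cite{Fujita} for a variant in symmetric plane domains. An exponential majorant also appears in the maximum modulus estimate of V.~Maz'ya and J.~Rossmann \cite{MR}. When no fluid crosses the boundary, that is, when $\ab\cdot\n\equiv0$, A.~Miranville and X.~Wang \cite{MW} replaced the exponential by a power. For explicit bounds related to uniqueness at small $R$ see \cite{GS}.

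The second way is to assume that no bound exists and to pass to a solution of the Euler equations. By this method M.~Korobkov, K.~Pileckas and R.~Russo removed all restrictions on the fluxes in bounded plane and axially symmetric domains \cite{KPR15}, and in exterior axially symmetric domains \cite{KPRext}. Lipschitz domains and rough data are considered in \cite{Zhang}. This argument does not say how large the bound is.

It is natural to ask whether a steady flow with inflow and outflow can really be exponentially larger than its data. To our knowledge, no bound polynomial in $R$ was known for general $\ab$, even in a disc. For large fluxes in a general plane domain we know of no explicit bound of any kind. Our main results are the following.

\begin{theo}\label{T1}
Let $\Omega\subset\R^2$ have $N+1$ boundary components, let $\ab\in W^{3/2,2}(\partial\Omega)$, $\fe\in L^2(\Omega)$, and put $\F=\sum_j|\F_j|$. Then every weak solution $\ue\in W^{1,2}(\Omega)$ of \eqref{NS} satisfies
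\begin{equation}\label{main1}
\|\ue\|_{W^{1,2}(\Omega)}+\|\ue\|_{L^\infty(\Omega)}\le C\nu\Bigl(1+\frac{\F}{\nu}\Bigr)^{24N}R^4\log^4R,
\end{equation}
where $C$ depends only on $\Omega$.
\end{theo}

Since $\F\le C\nu R$, this bound is polynomial in $R$ for all data. In the next theorem a vector field is called axially symmetric if its components in the cylindrical coordinates $(r,\theta,z)$ are independent of $\theta$. Swirl is allowed.

\begin{theo}\label{T2}
Let $\Omega\subset\R^3$, $\ab\in W^{3/2,2}(\partial\Omega)$ and $\fe\in L^2(\Omega)$ be axially symmetric. Let $\F$ be the sum of $|\F_j|$ over those components $\Gamma_j$ that do not meet the axis. Then every axially symmetric weak solution of \eqref{NS} satisfies
\begin{equation}\label{main2}
\|\ue\|_{W^{1,2}(\Omega)}\le C\nu\,e^{C\F/\nu}R^{72},
\end{equation}
where $C$ depends only on $\Omega$. In particular, if all the $\Gamma_j$ meet the axis, the bound is polynomial for arbitrary fluxes.
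\end{theo}

\begin{rem}
We do not expect the exponents to be optimal, but a bound linear in $R$ is false. In the annulus $1<r<2$ the field $\ue=\lambda r^{-1}\bigl(-\mathbf e_r+(1-r^{2-\lambda})\mathbf e_\theta\bigr)$ solves \eqref{NS} with $\nu=1$, $\fe=0$. As $\lambda\to\infty$, $R$ is of order $\lambda$ and $\|\nabla\ue\|_{L^2}$ is of order $\lambda^{3/2}$. We do not know whether the factor $e^{C\F/\nu}$ in \eqref{main2} is needed, and we prove nothing about three-dimensional flows without symmetry.
\end{rem}

\begin{rem}
By the Leray--Schauder theorem, \eqref{main1} and \eqref{main2} give a new proof of the existence theorems of \cite{KPR15} for smooth domains. It needs neither a limiting Euler flow nor a Morse--Sard theorem for Sobolev functions.
\end{rem}

Our starting point is the central idea of \cite{KPR15,KPRext}. The equation for the total head pressure $\Phi=p+\frac12|\ue|^2$ is integrated over a region bounded by level sets of $\Phi$. This bounds the integral of $|\nabla\Phi|$ over a level set by the flux times the distance of the level from the top level, and the coarea formula turns that bound into geometric information. In those papers the level sets are located with the help of the limiting Euler flow. One uses that its pressure is constant on each boundary component \cite{KP,Amick84} and that it obeys Bernoulli's law \cite{Kor}.

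Here we work with a single viscous solution. In Section~\ref{SB} we prove a Bernoulli law with a remainder, which shows that the level curves of $\Phi$ reaching the boundary are short for most levels. The gain is a power of the norm of $\ue$, and this is what removes the exponential in \eqref{Hopf}. In Section~\ref{SK} we derive a quantitative form of the level set estimate of \cite{KPR15,KPRext} and prove Theorem~\ref{T2}.

The coarea argument loses the factor $e^{C\F/\nu}$. In Section~\ref{SC} we replace it, in the plane, by an argument based on circulations. It uses the fact that the vorticity cannot vanish on a closed regular level curve of $\Phi$. This observation belongs to the theory of plane exterior flows, see \cite{Amick88,KPR19}. A lemma on harmonic functions is proved in the Appendix.

\section{Notations and preliminary results}

The two theorems are treated together as far as possible. The letters $c,C$ denote positive constants that depend only on $\Omega$, and $\|\cdot\|_q$ is the norm of $L^q(\Omega)$.

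In the plane case put $\D=\Omega$. In the axially symmetric case let $\D$ be the section of $\Omega$ by the half-plane $\{(r,z):r>0\}$. Then $\D$ is a plane Lipschitz domain bounded by Jordan curves $\Sigma_0,\dots,\Sigma_N$, where $\Sigma_0$ is the outer one. Only $\Sigma_0$ can meet the axis. We write $\D_j$ for the component of $\R^2\setminus\overline\D$ bounded by $\Sigma_j$.

In the axially symmetric case a subset of $\overline\D$ is identified with the set obtained by rotating it, and $dx$, $dS$ are the three-dimensional volume and area. The measure $|\gamma|=\int_\gamma dS$ of a curve is therefore its length if $n=2$, and the area that it sweeps out if $n=3$. In both cases
\begin{equation}\label{flux}
\sum_{j=0}^N\Bigl|\int_{\Sigma_j}\ab\cdot\n\,dS\Bigr|\le2\F .
\end{equation}

\subsection{Normalization and first estimates}

Dividing $\ue,\ab$ by $\nu$ and $p,\fe$ by $\nu^2$, we assume that $\nu=1$. We recall the estimate
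$$\|\mathbf v\|_{W^{2,q}(\Omega)}\le C_q\bigl(\|\mathbf g\|_q+\|\mathbf v\|_{W^{2-1/q,q}(\partial\Omega)}\bigr),\qquad1<q<\infty,$$
for solutions of the Stokes system with force $\mathbf g$, and the fact that weak solutions of \eqref{NS} belong to $W^{2,2}(\Omega)$; see \cite{Galdi}.

It suffices to consider solutions that are smooth in $\overline\Omega$. Indeed, approximate $\fe-(\ue\cdot\nabla)\ue$ and $\ab$ by smooth data with the same symmetry and fluxes, and solve the Stokes system. The solutions converge to $\ue$ in $W^{2,2}$, so they solve \eqref{NS} with smooth data converging to $\fe$ and $\ab$. After moving the gradient part of $\fe$ into the pressure, we may also assume that $\dv\fe=0$ in $\Omega$ and $\fe\cdot\n=0$ on $\partial\Omega$.

Put $K=1+\F\le CR$ and
$$
\begin{array}{lll}
X=\|\ue\|_{W^{1,2}}+\|\ue\|_\infty,&\quad Z=X^{7/4}&\quad\text{if }n=2,\\[3pt]
X=\|\ue\|_{W^{1,2}},&\quad Z=X^{2-1/72}&\quad\text{if }n=3 .
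\end{array}
$$
The natural size of $\Phi$ is $X^2$, and $Z$ will be the size of the errors. Throughout the paper we assume that
\begin{equation}\label{big}
X\ge C_1R^4
\end{equation}
with a large constant $C_1=C_1(\Omega)$, since otherwise there is nothing to prove.

The Stokes estimate gives
\begin{equation}\label{W2}
\|\ue\|_{W^{2,3/2}}\le CX^2,\qquad\text{and}\qquad\|\ue\|_{W^{2,2}}\le CX^2\ \text{ if }n=2 .
\end{equation}
Let $\Omega^h$ be the boundary strip of width $h=X^{-6/5}$. Then
\begin{equation}\label{trace}
\int_{\partial\Omega}|\nabla\ue|\,dS\le C\int_{\Omega^h}\Bigl(\frac{|\nabla\ue|}h+|\nabla^2\ue|\Bigr)dx\le C\bigl(h^{-1/2}X+h^{1/3}X^2\bigr)\le CZ .
\end{equation}

\subsection{The total head pressure and the stream function}

The function $\Phi=p+\frac12|\ue|^2$ satisfies
\begin{gather}
\nabla\Phi=\Delta\ue+\ue\times\curl\ue+\fe,\qquad\ue\cdot\nabla\Phi=\ue\cdot\Delta\ue+\fe\cdot\ue,\label{grad}\\
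\Delta\Phi-\dv(\Phi\ue)=|\curl\ue|^2-\fe\cdot\ue.\label{head}
\end{gather}

If $n=2$, put $\mathbf v^\perp=(-v_2,v_1)$ and $\omega=\partial_1u_2-\partial_2u_1$. Then
\begin{equation}\label{grad2}
\nabla\Phi=\nabla^\perp\omega-\omega\ue^\perp+\fe,\qquad-\Delta\omega+\ue\cdot\nabla\omega=\curl\fe .
\end{equation}
Fix points $x_j\in\D_j$, $j\ge1$, and let $\he$ be the linear combination of the fields $\nabla\log|x-x_j|$ that has the same fluxes as $\ue$. There is a single-valued function $\psi$ with
$$\ue=\nabla^\perp\psi+\he,\qquad\Delta\psi=\omega,\qquad|\he|\le CR .$$

If $n=3$, put $\omega=\partial_zu_r-\partial_ru_z$. Fix points $x_j\in\D_j$, $j\ge1$, and smooth axially symmetric solenoidal fields $\he_j$ in $\overline\Omega$, without swirl, such that $\he_j$ has flux $\delta_{ij}$ through $\Sigma_i$ for $i\ge1$. (One may take solutions of the Stokes system.) Let $\he$ be the combination of the $\he_j$ that has the same fluxes through the $\Sigma_i$ as $\ue$. Then $\|\he\|_{C^1}\le CR$, and there is a single-valued function $\psi$ on $\overline\D$ with
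$$\partial_r\psi=r(u_z-h_z),\qquad\partial_z\psi=-r(u_r-h_r).$$

In both cases the oscillation of $\psi$ on each $\Sigma_j$ is at most $CR$. We fix a value $\psi_j$ taken by $\psi$ on $\Sigma_j$.

\subsection{Some facts about level curves}

A number $t$ is called {\it regular} if it is a regular value both of $\Phi$ on $\overline\Omega$ and of $\Phi|_{\partial\Omega}$. By Sard's theorem almost every $t$ is regular. For such $t$ the set $\{\Phi=t\}\subset\overline\D$ consists of finitely many disjoint smooth curves. They are either {\it cycles} contained in $\D$ or {\it arcs} that end transversally on $\partial\D$. We denote by $\alpha(t)$ the total measure of the arcs.

A cycle is {\it essential} if it does not bound a disc in $\D$. An essential cycle $\gamma$ surrounds some $\D_j$ with $j\ge1$, and hence
\begin{equation}\label{long}
|\gamma|\ge c .
\end{equation}

\begin{lem}\label{Ltop}
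There is $\alpha_0=\alpha_0(\Omega)\in(0,1)$ such that the following holds for every regular $t$ with $\alpha(t)<\alpha_0$.

{\rm(i)} On each $\Sigma_j$ the function $\Phi-t$ has a constant sign outside a set of measure at most $C\alpha(t)<\frac12|\Sigma_j|$. We call $\Sigma_j$ positive or negative accordingly.

{\rm(ii)} Remove from $\D$ the essential cycles of $\{\Phi=t\}$, and let $U$ be a component of the rest whose boundary contains a positive $\Sigma_j$. Then every $\Sigma_i\subset\partial U$ is positive, and $\nabla\Phi$ points into $U$ on the cycles contained in $\partial U$. Moreover, $U$ meets no essential cycle of a regular level $t'<t$.
\end{lem}

\begin{proof}
Let $\lambda$ be an arc with one end on $\Sigma_j$. The curves $\Sigma_i$ are at a positive distance from each other, and those with $i\ge1$ are at a positive distance from the axis. So for small $\alpha_0$ the arc avoids a fixed neighbourhood of every $\Sigma_i$, $i\ne j$. Its other end therefore lies on $\Sigma_j$, and it divides $\D$ into two parts.

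By the Poincar\'e inequality in $BV(\Omega)$, one of the parts has volume at most $C|\lambda|$. We call it the cap of $\lambda$. It is too small to contain the neighbourhood of another $\Sigma_i$, so it is a Jordan domain bounded by $\lambda$ and by a piece of $\Sigma_j$, its base. By the trace inequality in $BV(\Omega)$, the base has measure at most $C|\lambda|$. (See \cite{EG} for both inequalities.) Any two caps are disjoint or nested.

Travel around $\Sigma_j$, bypassing each maximal cap along the outer side of its arc. The function $\Phi-t$ does not vanish on the way, which proves (i).

Now remove from $U$ the closed maximal caps and the closed maximal discs bounded by inessential cycles. The remaining set $U'$ is connected, and $\Phi\ne t$ in it. It is adjacent to every cycle of $\partial U$ and, outside the bases, to every $\Sigma_i\subset\partial U$. Hence $\Phi>t$ in $U'$, and the first two claims of (ii) follow. A cycle of level $t'<t$ that meets $U$ must lie in a cap or in a disc, so it is not essential.
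\end{proof}

\section{Bernoulli's law with a remainder}\label{SB}

In an inviscid flow $\Phi$ is constant along streamlines. We use the converse statement, in an approximate form: $\psi$ varies little along most level curves of $\Phi$. An arc then stays in the region where $\psi$ is close to its boundary values. In that region the velocity is small in the mean, and so is $\nabla\Phi$.

\begin{lem}\label{LB}
We have $\displaystyle\int_\R\min\{1,\alpha(t)\}\,dt\le CZ$.
\end{lem}

Put $\varrho=\min_j|\psi-\psi_j|$. For a number $q\ge2\max_{\partial\D}\varrho$, to be chosen below, let
$$E=\{\varrho\le2q\},\qquad E'=\{q<\varrho<2q\}.$$
If an arc of level $t$ is not contained in $E$, then the variation of $\psi$ along $\{\Phi=t\}\cap E'$ is at least $q$. By the coarea formula, the integral of this variation with respect to $t$ is the plane integral of $|\det(\nabla\psi,\nabla\Phi)|$ over $E'$. For the other regular levels, $\alpha(t)\le|\{\Phi=t\}\cap E|$. A second use of the coarea formula gives
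\begin{equation}\label{split}
\int_\R\min\{1,\alpha(t)\}\,dt\le\frac1q\int_{E'}|(\ue-\he)\cdot\nabla\Phi|\,dx+\int_E|\nabla\Phi|\,dx .
\end{equation}
We shall have $|\he|\le Cq$. It is therefore enough to prove that
\begin{equation}\label{two}
\int_E|\nabla\Phi|\,dx\le CZ,\qquad\int_{E'}|\ue\cdot\nabla\Phi|\,dx\le CqZ .
\end{equation}
Below, $T$ is a primitive of the indicator function of $\bigcup_j[\psi_j-2q,\psi_j+2q]$ such that $|T|\le Cq$.

\subsection{The plane case}

Take $q=X^{1/2}$, which is admissible by \eqref{big}. Let $0\le\zeta\le C$ be a Lipschitz function vanishing on $\partial\Omega$. Multiplying the vorticity equation in \eqref{grad2} by $\zeta^2\omega$ and integrating by parts, we get
\begin{equation}\label{enst}
\int_\Omega\zeta^2|\nabla\omega|^2dx\le C\int_\Omega\omega^2\bigl(|\nabla\zeta|^2+|\ue\cdot\nabla\zeta|\bigr)dx+CR^2 .
\end{equation}

First take $\zeta=d=\dist(\cdot,\partial\Omega)$. This gives $\|d\,\nabla\omega\|_2\le CX^{3/2}$. Split $\Omega$ into $\{d>h\}$ and $\{d\le h\}$ with $h=X^{-1/2}$, and use \eqref{W2} in the second part. We obtain
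\begin{equation}\label{L1}
\|\nabla\omega\|_1\le C\bigl(h^{-1/2}X^{3/2}+h^{1/2}X^2\bigr)\le CX^{7/4}.
\end{equation}

Next take $\zeta=\min\{1,(2\varrho/q-1)_+\}$, for which $|\nabla\zeta|\le CX^{1/2}$. Since $\zeta$ is a function of $\psi$, we have $|\ue\cdot\nabla\zeta|=|\he\cdot\nabla\zeta|\le CX$. Thus \eqref{enst} yields
\begin{equation}\label{L2}
\|\nabla\omega\|_{L^2(E')}\le CX^{3/2}.
\end{equation}

Finally,
$$\int_E|\nabla\psi|^2dx=\int_{\partial\Omega}T(\psi)\,\partial_\n\psi\,dS-\int_\Omega T(\psi)\,\omega\,dx\le CqX,$$
so that $\|\ue\|_{L^2(E)}\le CX^{3/4}$. Now \eqref{grad}, \eqref{grad2}, \eqref{L1} and \eqref{L2} give
\begin{gather*}
\int_E|\nabla\Phi|\,dx\le\|\nabla\omega\|_1+\|\omega\|_2\|\ue\|_{L^2(E)}+CR\le CX^{7/4},\\
\int_{E'}|\ue\cdot\nabla\Phi|\,dx\le\|\ue\|_{L^2(E)}\bigl(\|\nabla\omega\|_{L^2(E')}+R\bigr)\le CX^{9/4}.
\end{gather*}
This is \eqref{two}. \qed

\medskip
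We record one more estimate for later use. Let $\mathbf A$ be an extension of $\ab$ with $\|\mathbf A\|_{W^{2,2}}\le CR$. By Hardy's inequality $\|(\ue-\mathbf A)/d\|_2\le CX$. Hence $\int_\Omega|\ue||\nabla\omega|\,dx\le CX^{5/2}+CRX^{7/4}$. Since also $\|\nabla\Phi\|_1\le CX^2$, we conclude that
\begin{equation}\label{jac}
\int_\Omega|\nabla^\perp\psi\cdot\nabla\Phi|\,dx\le CX^{5/2}.
\end{equation}

\subsection{The axially symmetric case}

Put $\eta=X^{-1/9}$ and $G=\{x\in\D:\dist(x,\partial\D)>\eta\}$. Then $r>\eta$ in $G$, and $\Omega\setminus G$ has volume at most $C\eta$. Since $\|\ue\|_4\le CX$, the norm of $\nabla\psi$ in $L^4(\D;dr\,dz)$ is at most $CX$. So $\psi$ is H\"older continuous with exponent $\frac12$ and constant $CX$. We take
$$q=C\eta^{1/2}X=CX^{17/18}$$
with $C$ so large that $\varrho\le q/2$ outside $G$. In particular, $E'\subset G$.

\medskip
{\sc Step 1. The swirl.} The function $\Theta=ru_\theta$ vanishes on the axis and satisfies
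$$-\Delta\Theta+\frac2r\partial_r\Theta+\ue\cdot\nabla\Theta=rf_\theta .$$
Multiply this equation by $(\Theta-k)_+$ with $k>\max_{\partial\Omega}|\Theta|$. Both first order terms integrate to zero, so that $\|\nabla(\Theta-k)_+\|_2^2=\int_\Omega rf_\theta(\Theta-k)_+\,dx$. The same applies to $-\Theta$. As $\fe\in L^2$ and $2>n/2$, Stampacchia's iteration \cite{St} gives $|\Theta|\le CR$. Using $\|\ue\|_6\le CX$ in the tube $\{r<\eta\}$, we deduce
\begin{equation}\label{swirl}
\|u_\theta\|_2\le C\bigl(R\eta^{-1}+\eta^{2/3}X\bigr)\le CX^{1-1/72}.
\end{equation}

{\sc Step 2. The vorticity.} The function $\varpi=\omega/r$ satisfies
$$-\Delta\varpi-\frac2r\partial_r\varpi+\ue\cdot\nabla\varpi=\frac{\partial_z(\Theta^2)}{r^4}+\frac{(\curl\fe)_\theta}r .$$
Let $\zeta(r,z)$ be a cut-off function equal to $1$ in $G$ and to $0$ within distance $\eta/2$ of $\partial\D$, with $|\nabla\zeta|\le C/\eta$. Put $Y=\|\nabla(\zeta\varpi)\|_2$. The $L^2$ norm of $\varpi$ on the support of $\zeta$ is at most $CX/\eta$, and therefore $\|\zeta\varpi\|_3\le C(XY/\eta)^{1/2}$.

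Multiply the equation by $\zeta^2\varpi$. The convective term contributes at most
$$\int_\Omega\zeta\varpi^2|\ue||\nabla\zeta|\,dx\le C\eta^{-1}(X/\eta)\|\ue\|_6\|\zeta\varpi\|_3\le C(X/\eta)^{5/2}Y^{1/2}.$$
After an integration by parts, the right-hand side contributes at most $C\eta^{-4}R^2\|\nabla(\zeta^2\varpi)\|_2\le CX(Y+\eta^{-2}X)$. Thus
$$Y^2\le C\bigl(\eta^{-4}X^2+(X/\eta)^{5/2}Y^{1/2}+XY\bigr),$$
and $Y\le C\eta^{-2}X^{5/3}=CX^{17/9}$.

Let $\mathbf V=-\curl(\omega\mathbf e_\theta)$ be the meridional part of $\Delta\ue$. We have $|\mathbf V|\le C(|\nabla\varpi|+|\varpi|)$. Using \eqref{W2} outside $G$, we get
\begin{equation}\label{V}
\|\mathbf V\|_{L^2(G)}\le CX^{17/9},\qquad\|\mathbf V\|_1\le C\bigl(X^{17/9}+\eta^{1/3}X^2\bigr)\le CZ .
\end{equation}

{\sc Step 3. The velocity in $E$.} By \eqref{W2}, $\|\ue\|_{W^{1,3}}\le CX^2$. Interpolation gives $\|\ue\|_{W^{1,\mu}}\le CX^{1+1/36}$ for some $\mu>2$. Since $1/r$ belongs to $L^{\mu/(\mu-1)}(\Omega)$, the field $\mathbf v=(u_r-h_r,u_z-h_z)$ has norm at most $CX^{1+1/36}$ in $W^{1,1}(\D;dr\,dz)$. Integration by parts in $\D$ and the trace inequality yield
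\begin{align*}
\int_E|\mathbf v|^2dx&=2\pi\int_\D\bigl(v_z\,\partial_rT(\psi)-v_r\,\partial_zT(\psi)\bigr)dr\,dz\\
&\le CqX^{1+1/36}\le CX^{2-1/36}.
\end{align*}
Together with \eqref{swirl} this shows that $\|\ue\|_{L^2(E)}\le CX^{1-1/72}$.

\medskip
{\sc Step 4. Conclusion.} The field $\nabla\Phi$ is meridional. Hence \eqref{grad} and \eqref{V} give
$$\int_E|\nabla\Phi|\,dx\le\|\mathbf V\|_1+CX\|\ue\|_{L^2(E)}+CR\le CZ .$$
Since $|u_\theta|\le CR/\eta$ in $G$, we also have
$$\int_G|\ue\cdot\nabla\Phi|\,dx\le C\bigl(X\cdot X^{17/9}+R\eta^{-1}X^2+RX\bigr)\le CX^{26/9}\le CqX^{2-1/18}.$$
This proves \eqref{two} and completes the proof of Lemma~\ref{LB}. \qed

\section{The estimate on level sets}\label{SK}

Let $p_j$ be a median of $\Phi$ on $\Sigma_j$ with respect to $dS$. We call $t$ a {\it good level} if it is regular, differs from all the $p_j$, and satisfies $\alpha(t)<\alpha_0$. By Lemma~\ref{LB}, the levels that are not good form a set of measure at most $CZ$. For a good level $t$, the curve $\Sigma_j$ is positive exactly when $p_j>t$.

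\begin{lem}\label{Lp}
For every $j$ we have $\displaystyle\int_{\Sigma_j}|\Phi-p_j|\,dS\le CZ$.
\end{lem}

\begin{proof}
The integral is equal to
$$\int_{p_j}^\infty|\Sigma_j\cap\{\Phi>t\}|\,dt+\int_{-\infty}^{p_j}|\Sigma_j\cap\{\Phi<t\}|\,dt .$$
By Lemma~\ref{Ltop}\,(i), both integrands are at most $C\min\{1,\alpha(t)\}$ for almost all $t$. It remains to apply Lemma~\ref{LB}.
\end{proof}

Put
$$p_*=\max_jp_j,\qquad\delta=p_*-\min_jp_j,\qquad\sigma_0=C_0RZ/K .$$
Since $K\le CR$, we can fix $C_0=C_0(\Omega)$ so that $\sigma_0\ge Z$ and the levels that are not good have measure at most $\sigma_0/100$. We also fix a curve $\Sigma_*$ among the $\Sigma_j$ with $p_j=p_*$.

A number $s\in(0,\delta)$ will be called {\it good} if $t=p_*-s$ is a good level. For such $s$ let $U_s$ be the component from Lemma~\ref{Ltop}\,(ii) that is adjacent to $\Sigma_*$. Let $\gamma(s)$ be the union of the essential cycles contained in $\partial U_s$. Some $\Sigma_j$ is negative, so $\gamma(s)$ is not empty. The last assertion of Lemma~\ref{Ltop} gives
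\begin{equation}\label{mono}
U_s\cup\gamma(s)\subset U_{s'}\qquad\text{for good }s<s'.
\end{equation}

The next lemma is the counterpart of the key estimate in \cite[Section 5]{KPRext}.

\begin{lem}\label{Lkey}
For every good $s\ge\sigma_0$,
\begin{equation}\label{key}
\int_{\gamma(s)}|\nabla\Phi|\,dS+\int_{U_s}|\curl\ue|^2dx\le CKs .
\end{equation}
Moreover,
\begin{equation}\label{energy}
\|\ue\|_{W^{1,2}}^2\le C(K\delta+RZ).
\end{equation}
\end{lem}

\begin{proof}
Let $t=p_*-s$. Equation \eqref{head} remains true with $\Phi-t$ in place of $\Phi$, and we integrate it over $U_s$. On $\gamma(s)$ we have $\Phi=t$ and $\partial_\n\Phi=-|\nabla\Phi|$. So the left-hand side of \eqref{key} equals
$$\int_{U_s}\fe\cdot\ue\,dx+\sum_{\Sigma_j\subset\partial U_s}\int_{\Sigma_j}\bigl(\partial_\n\Phi-(\Phi-t)\,\ab\cdot\n\bigr)dS .$$
The first term is at most $RX$. The fields $\Delta\ue=-\curl\curl\ue$ and $\fe$ have zero flux through each component of $\partial\Omega$. Hence \eqref{grad} and \eqref{trace} give $|\int_{\Sigma_j}\partial_\n\Phi\,dS|\le CRZ$. For $\Sigma_j\subset\partial U_s$ we have $0<p_j-t\le s$. By Lemma~\ref{Lp} and \eqref{flux}, the remaining terms add up to at most $2\F s+CRZ$. Since $RZ\le CKs$, this proves \eqref{key}.

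The same computation on the whole of $\Omega$, with $t=\min_jp_j$, gives $\|\curl\ue\|_2^2\le2\F\delta+CRZ$. As $\ue$ is solenoidal, $\|\ue\|_{W^{1,2}}\le C(\|\curl\ue\|_2+R)$, and \eqref{energy} follows.
\end{proof}

Let $g\in L^2(\Omega)$ be a Borel function. By \eqref{key} and the Cauchy--Schwarz inequality, for good $s\ge\sigma_0$ we have
\begin{equation}\label{CS}
\Bigl(\int_{\gamma(s)}|g|\,dS\Bigr)^2\le CKs\,m_g(s),\qquad m_g(s)=\int_{\{\Phi=p_*-s\}}\frac{g^2}{|\nabla\Phi|}\,dS .
\end{equation}
By the coarea formula, $\int m_g(s)\,ds\le\|g\|_2^2$.

\begin{proof}[\bf Proof of Theorem \ref{T2}]
Suppose that $\delta>\sigma_0$, and take $g=1$ in \eqref{CS}. By \eqref{long}, $m_1(s)\ge c/(Ks)$ for good $s\in(\sigma_0,\delta)$. Integration in $s$ gives
$$\frac cK\Bigl(\log\frac\delta{\sigma_0}-\frac1{100}\Bigr)\le\int_\Omega dx .$$
Thus in every case $\delta\le e^{CK}\sigma_0$. Now \eqref{energy} becomes $X^2\le Ce^{CK}RX^{2-1/72}$, which implies \eqref{main2}.
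\end{proof}

\section{Large fluxes in the plane: obtaining a contradiction}\label{SC}

From now on $n=2$. If $N=0$, then $\delta=0$. For $N\ge1$ we improve the bound $\delta\le e^{CK}\sigma_0$ as follows.

\begin{lem}\label{Lgap}
There is $C_2=C_2(\Omega)$ such that $\delta\le2\Lambda^{2N-1}\sigma_0$, where $\Lambda=C_2K^3$.
\end{lem}

Let us describe the idea first. Along a family of nested cycles the absolute value of the circulation of $\ue$ increases with $\Phi$. If $\delta$ is large, the circulation is therefore large on cycles whose level is close to $p_*$. By \eqref{key} the flow between these cycles and $\Sigma_*$ is almost irrotational, and on $\Sigma_*$ its velocity is small. A harmonic function with a bounded number of critical points cannot behave in this way.

The monotonicity of the circulation comes from the following fact (cf.\ \cite{Amick88,KPR19}).

\begin{lem}\label{Lsign}
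Let $\Psi$ and $w$ be smooth functions in an open subset $O$ of $\Omega$ such that $\nabla\Psi=\nabla^\perp w-w\ue^\perp$. Let $\beta\subset O$ be a closed level curve of $\Psi$ on which $\nabla\Psi\ne0$, with the unit tangent $\tau$ determined by $\tau^\perp=\nabla\Psi/|\nabla\Psi|$. Then $w$ has no zeros on $\beta$, and
\begin{equation}\label{circ}
\int_\beta\ue\cdot\tau\,dS=-\int_\beta\frac{|\nabla\Psi|}w\,dS .
\end{equation}
If two such curves bound an annulus in $O$, then $w$ has no zeros in this annulus.
\end{lem}

\begin{proof}
On $\beta$ we have $|\nabla\Psi|=\partial_\tau w-w\,\ue\cdot\tau$. So $\partial_\tau w>0$ at every zero of $w$, and a periodic function with this property has no zeros. Dividing by $w$ and integrating, we get \eqref{circ}.

Let $\A$ be the annulus, and take $0<\epsilon<\min_{\partial\A}|w|$. Choose a smooth function $k$ such that $k'$ is even, positive on $(-\epsilon,\epsilon)$ and zero elsewhere. Then $k_1(y)=\int_{-\infty}^y\xi k'(\xi)\,d\xi$ vanishes for $|y|\ge\epsilon$. The field $\nabla w-w\ue=-\nabla^\perp\Psi$ is solenoidal and tangent to $\partial\A$, so it is orthogonal to $\nabla k(w)$ in $L^2(\A)$. This means that
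$$\int_\A k'(w)|\nabla w|^2dx=\int_\A\ue\cdot\nabla k_1(w)\,dx=0 .$$
Hence $\nabla w=0$ wherever $|w|<\epsilon$. The zero set of $w$ is thus open and closed in $\A$. It is not the whole of $\A$, so it is empty.
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{Lgap}]
Suppose that $\delta>2\Lambda^{2N-1}\sigma_0$. We show that this is impossible when $C_2$ is large. The constants $c,C$ below do not depend on $C_2$.

We shall use the following consequence of \eqref{CS}. Let $I\subset(\sigma_0,\delta)$ be an open interval of length at least $\frac14\sup I$. The good numbers fill more than half of $I$. So for each $g\in L^2(\Omega)$ there is a good $s\in I$ with
\begin{equation}\label{choice}
\int_{\gamma(s)}|g|\,dS\le CK^{1/2}\|g\|_2 .
\end{equation}

{\sc Step 1. A long range of levels with constant topology.}
For good $s$ let $n_1(s)$ be the number of curves $\Sigma_j$ in $\partial U_s$, and let $n_2(s)$ be the number of all components of $\partial U_s$. Each component of $\R^2\setminus U_s$ contains some $\D_j$. Hence $1\le n_1<n_2\le N+1$, and by \eqref{mono} both functions are nondecreasing. Their sum takes at most $2N-1$ values.

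Choose a good number in each of the $2N$ intervals $(\Lambda^k\sigma_0,2\Lambda^k\sigma_0)$, $0\le k\le2N-1$. At two consecutive ones, say $\sigma<S$, the values of $n_1$ agree and so do the values of $n_2$. We have
$$\sigma>\sigma_0,\qquad S\ge\Lambda\sigma/2 .$$
For good $s\in[\sigma,S]$, every component of $\R^2\setminus U_\sigma$ contains exactly one component of $\R^2\setminus U_s$, and no new $\Sigma_j$ enters $\partial U_s$. Therefore $\gamma(s)$ consists of a fixed number $m\in[1,N]$ of cycles $\gamma_1(s),\dots,\gamma_m(s)$. The cycles $\gamma_i(\sigma)$ and $\gamma_i(S)$ bound an annulus $\A_i\subset\Omega$, and these annuli are disjoint. The cycles $\gamma_i(s)$ separate the two boundary curves of $\A_i$ and are ordered by $s$.

Put $\e=(K\sigma)^{1/2}$. By \eqref{key} and $\sigma\ge X^{7/4}$,
\begin{equation}\label{eps}
\|\omega\|_{L^2(U_s)}\le C\e\ \text{ for good }s\in[\sigma,4\sigma],\qquad R+X^{3/4}\le C\e .
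\end{equation}
By the definition of $\Lambda$,
\begin{equation}\label{gap}
S^{1/2}\ge(C_2/2)^{1/2}K\e .
\end{equation}
In Steps 2 and 3 we fix $i$ and write $\A=\A_i$.

\medskip
{\sc Step 2. Removing the force.}
The outward flux of $\ue$ through one of the two boundary curves of $\A$ is nonpositive. Let $\mathcal H$ be the space of functions in $W^{1,2}(\A)$ that are constant on this curve and vanish on the other one. For $v\in\mathcal H$ we have $\int_\A v\,\ue\cdot\nabla v\,dx\le0$. By the Lax--Milgram lemma there is $v\in\mathcal H$ such that
$$\int_\A\bigl(\nabla v-v\ue-\fe^\perp\bigr)\cdot\nabla\varphi\,dx=0\quad\text{for all }\varphi\in\mathcal H,$$
and $\|\nabla v\|_{L^2(\A)}\le R$. Extended to the plane by constants, $v$ vanishes on some $\D_j$. Hence $\|v\|_{L^2(\A)}\le CR$ by the Poincar\'e inequality.

The field $\nabla v-v\ue-\fe^\perp$ is solenoidal and has zero flux through both boundary curves. So there is a single-valued function $P$ in $\A$ with
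$$\nabla P=\nabla^\perp v-v\ue^\perp+\fe,\qquad\|\nabla P\|_{L^2(\A)}\le CRX .$$
Both $v$ and $P$ are smooth in $\A$. By \eqref{grad2}, the functions $\Psi=\Phi-P$ and $w=\omega-v$ satisfy the equation of Lemma~\ref{Lsign}.

Apply \eqref{choice} to the function $|\nabla P|$, extended by zero. We find good numbers
$$s_1\in(\sigma,2\sigma),\quad s_2\in(3\sigma,4\sigma),\quad s_3\in(S/4,S/2),\quad s_4\in(3S/4,S)$$
such that the oscillation of $P$ on each $\gamma_i(s_k)$ is at most $CK^{1/2}RX$.

The annulus $\A$ surrounds some $\D_j$. Every horizontal line through $\D_j$ contains a segment that crosses $\A$, and this segment meets all four cycles. By Fubini's theorem the integral of $|\nabla P|$ over one of these segments is at most $CRX$. After subtracting a constant from $P$, we get from \eqref{big}
\begin{equation}\label{Psmall}
|P|\le CK^{1/2}RX\le\sigma/10\quad\text{on }\gamma_i(s_k),\quad k=1,\dots,4 .
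\end{equation}

{\sc Step 3. The circulation is large.}
By \eqref{Psmall} there is a regular value $t_0$ of $\Psi$ such that $\Psi>t_0$ on $\gamma_i(s_1)$ and $\Psi<t_0$ on $\gamma_i(s_2)$. Some cycle of $\{\Psi=t_0\}$ separates these two curves. Let $\beta$ be the separating cycle nearest to $\gamma_i(s_1)$. On $\beta$ the gradient of $\Psi$ points to the side of $\gamma_i(\sigma)$.

In the same way, for almost every $t$ in an interval $I$ of length $S/8$ we find a cycle $\beta_t\subset\{\Psi=t\}$ that separates $\gamma_i(s_3)$ from $\gamma_i(s_4)$, and on which $\nabla\Psi$ points to the side of $\gamma_i(\sigma)$. Let $\A^t$ be the annulus between $\beta$ and $\beta_t$. With the orientations of Lemma~\ref{Lsign}, Stokes' formula reads
$$\int_{\A^t}(w+v)\,dx=\int_{\beta_t}\ue\cdot\tau\,dS-\int_\beta\ue\cdot\tau\,dS .$$
By that lemma $w$ has one sign on the closure of $\A^t$. Using \eqref{circ} for $\beta_t$, we obtain
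\begin{equation}\label{Q}
\int_{\beta_t}\frac{|\nabla\Psi|}{|w|}\,dS+\int_{\A^t}|w|\,dx\le Q:=\Bigl|\int_\beta\ue\cdot\tau\,dS\Bigr|+\|v\|_{L^1(\A)} .
\end{equation}

The annuli $\A^t$ are totally ordered by inclusion. Hence their union $\A'$ satisfies $\int_{\A'}|w|\,dx\le Q$, and it contains all the $\beta_t$ with at most one exception. By \eqref{long}, \eqref{Q} and the Cauchy--Schwarz inequality,
$$c\le|\beta_t|^2\le Q\int_{\{\Psi=t\}\cap\A'}\frac{|w|}{|\nabla\Psi|}\,dS$$
for almost all $t\in I$. Integration in $t$ gives $cS\le Q^2$.

For good $s\in[\sigma,4\sigma]$, the circulations along $\beta$ and along $\gamma_i(s)$ differ from the circulation along $\gamma_i(\sigma)$ by at most $C\e$, in view of \eqref{eps}. Also $\|v\|_{L^1(\A)}\le C\e$. For large $C_2$ it follows from \eqref{gap} that
\begin{equation}\label{large}
\Bigl|\int_{\gamma_i(s)}\ue\cdot\tau\,dS\Bigr|\ge cS^{1/2}\qquad\text{for good }s\in[\sigma,4\sigma],\quad i=1,\dots,m .
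\end{equation}

{\sc Step 4. The stream function has a large jump.}
By \eqref{jac} and the coarea formula, there are good numbers $s\in(\sigma,2\sigma)$ and $s'\in(3\sigma,4\sigma)$ such that the variation of $\psi$ along $\gamma(s)\cup\gamma(s')$ is at most $CX^{5/2}/\sigma\le CX^{3/4}$. So there are constants $c_i,c_i'$ with
\begin{equation}\label{const}
|\psi-c_i|\le C\e\ \text{ on }\gamma_i(s),\qquad|\psi-c_i'|\le C\e\ \text{ on }\gamma_i(s').
\end{equation}

Let $A_i$ be the annulus between $\gamma_i(s)$ and $\gamma_i(s')$. Let $\xi$ be the harmonic function in $A_i$ that equals $0$ on $\gamma_i(s)$ and $1$ on $\gamma_i(s')$. The number $\kappa=\int_{A_i}|\nabla\xi|^2dx$ is the flux of $\nabla\xi$ through any cycle separating these two curves. Applying \eqref{choice} on $(2\sigma,3\sigma)$ to $|\nabla\xi|$, extended by zero, we get $\kappa\le C(K\kappa)^{1/2}$. Thus $\kappa\le CK$.

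By Green's formula,
$$\int_{\gamma_i(s')}\partial_\n\psi\,dS-\int_{A_i}\xi\omega\,dx=\int_{\partial A_i}\psi\,\partial_\n\xi\,dS .$$
The first integral is, up to its sign, the circulation of $\ue$, because $\he$ is a gradient. The derivative $\partial_\n\xi$ has a constant sign on each boundary curve. So by \eqref{const} the right-hand side differs from $\kappa(c_i'-c_i)$ by at most $C\kappa\e$. Now \eqref{eps}, \eqref{gap} and \eqref{large} give, for large $C_2$,
\begin{equation}\label{jump}
|c_i'-c_i|\ge cS^{1/2}/K-C\e\ge cC_2^{1/2}\e,\qquad i=1,\dots,m .
\end{equation}

{\sc Step 5. The contradiction.}
Let $D$ be the union of $U_{s'}$ and of the sets $\overline\D_j$ with $\Sigma_j\subset\partial U_{s'}$. Its boundary is $\gamma(s')$. On $\Sigma_j$ we have $\nabla^\perp\psi=\ab-\he$. We can therefore extend $\psi$ into these $\D_j$, as a function of class $W^{2,2}_{\rm loc}$, so that $\|\psi-\psi_j\|_{W^{2,2}(\D_j)}\le CR$ and $\psi=\psi_j$ outside a fixed thin neighbourhood of $\Sigma_j$. By \eqref{eps},
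$$\|\Delta\psi\|_{L^2(D)}\le C\e .$$
Moreover, $\psi$ is constant on a fixed disc $B$ in the set $\D_j$ bounded by $\Sigma_*$.

We may assume that $D$ lies in a fixed disc. This is clear if $\D_0\not\subset D$. Otherwise we add the point at infinity to $D$ and apply the inversion centred at a point $x_j$ with $\D_j\not\subset D$. The inversion preserves harmonic functions. It changes the radius of $B$ and the $L^2$ norm of $\Delta\psi$ by bounded factors only.

Let $H$ be the harmonic function in $D$ that equals $c_i'$ on $\gamma_i(s')$. The Green function of $D$ is dominated by that of the fixed disc, which is bounded in $L^2$ uniformly with respect to the pole. With \eqref{const} and the maximum principle this gives $|H-\psi|\le C\e$ in $D$. In particular,
$$\osc_BH\le C\e .$$
On the other hand, \eqref{const} and \eqref{jump} show that $|H-c_i'|\ge cC_2^{1/2}\e$ on $\gamma_i(s)$ for every $i$. Lemma~\ref{Lharm} of the Appendix then gives $\osc_BH\ge cC_2^{1/2}\e$. For large $C_2$ these two estimates are incompatible.
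\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T1}]
Put $L=K^{6N}R$. By Lemma~\ref{Lgap} and \eqref{energy},
$$\|\ue\|_{W^{1,2}}^2\le CLX^{7/4}.$$
The Brezis--Gallouet inequality \cite{BG} states that
$$\|\ue\|_\infty\le C\bigl(1+\|\ue\|_{W^{1,2}}\bigr)\log^{1/2}\bigl(2+\|\ue\|_{W^{2,2}}\bigr).$$
Together with \eqref{W2} it yields $X^2\le CLX^{7/4}\log X$, and hence $X\le CL^4\log^4L$. Since $\log L\le C\log R$, this is \eqref{main1}.
\end{proof}

\section{Appendix: Lemma from complex analysis}

\begin{lem}\label{Lharm}
Let $D\subset\{|z|<\rho\}\subset\mathbb C$ be a domain bounded by $m$ disjoint smooth Jordan curves $\gamma_i'$. Let $A_i\subset D$ be annuli with disjoint closures, each bounded by $\gamma_i'$ and by a smooth Jordan curve $\gamma_i\subset D$. Suppose that $H\in C(\overline D)$ is harmonic in $D$, and that for some constants $c_i'$ and $b>0$
$$H=c_i'\ \text{ on }\gamma_i',\qquad|H-c_i'|\ge b\ \text{ on }\gamma_i,\qquad i=1,\dots,m .$$
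Then $\osc_BH\ge c\,b$ for every disc $B\subset D\setminus\bigcup_i\overline A_i$ of radius $\rho_0$, where $c>0$ depends only on $m$, $\rho$ and $\rho_0$.
\end{lem}

\begin{proof}
By the maximum principle $H-c_i'$ has one sign in $A_i$. So $H_i=|H-c_i'|$ is harmonic there. Take a regular value $b'\in(b/2,b)$ of all the $H_i$. By the maximum principle again, no cycle of $\{H_i=b'\}$ bounds a disc in $A_i$, and no two of them bound an annulus. Hence there is exactly one such cycle, and $A_i'=\{z\in A_i:H_i<b'\}$ is an annulus.

Under a conformal map of $A_i'$ onto a round annulus, $H_i$ becomes an affine function of the logarithm of the radius. Thus there is a holomorphic covering map $\phi$ from the strip $\{0<\operatorname{Re}\zeta<b'\}$ onto $A_i'$ with $H_i(\phi(\zeta))=\operatorname{Re}\zeta$. Since $|\phi|<\rho$, Cauchy's estimate gives $|\phi'|\le2\rho/b'$ on the middle line of the strip. Consequently
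$$|\nabla H|\ge\frac b{4\rho}\qquad\text{on the Jordan curve }\lambda_i=\{H_i=b'/2\}.$$

Let $D'\supset B$ be the subdomain of $D$ bounded by the curves $\lambda_i$. On each $\lambda_i$ the field $\nabla H$ is normal and does not vanish. By the argument principle, the holomorphic function $g=\partial_1H-\mathrm i\,\partial_2H$ has exactly $m-2$ zeros $z_k$ in $D'$, counted with multiplicity. (In particular, $m\ge2$.) The function $g/\prod_k(z-z_k)$ has no zeros in $D'$, so its modulus attains its minimum on $\partial D'$. Therefore
$$|\nabla H(z)|\ge\frac b{4\rho}\prod_k\frac{|z-z_k|}{2\rho}\qquad\text{in }D'.$$
The disc concentric with $B$ and of radius $\rho_0/2$ contains a point at distance at least $\rho_0/(2\sqrt m)$ from all the $z_k$. At this point $|\nabla H|\ge cb$. The assertion now follows from the interior gradient estimate for harmonic functions.
\end{proof}

\end{document}
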